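\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{citethm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sz}{\mathit{Sz}}
\newcommand{\rSz}{\widetilde{\mathit{Sz}}}
\newcommand{\HFa}{\widehat{\mathit{HF}}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
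\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\colim}{colim}

\begin{document}

\title[Szab\'o homology is not Floer homology]{Szab\'o homology is not the Floer homology of the branched double cover}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 57K18. Secondary: 57R58, 16S37}

\begin{abstract}
We disprove the conjecture that Szab\'o's geometric spectral sequence converges to the Heegaard Floer homology of the branched double cover.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
Ozsv\'ath and Szab\'o discovered that the reduced Khovanov homology of a link, over $\FF=\ZZ/2$, is the second page of a spectral sequence converging to $\HFa$ of the branched double cover of its mirror~\cite{Kho00,OS05}. The higher differentials come from the higher-dimensional faces of the cube of resolutions, and count holomorphic polygons. Lipshitz, Ozsv\'ath and Thurston later gave an algorithm for them, using bordered Floer homology~\cite{LOT}.

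Szab\'o found a closed formula which seemed to do the same job~\cite{Sza15}. He assigned a map to each face of the cube by a short list of planar rules, and proved that the sum of these maps is a differential. Its homology $\Sz(L)$ is a link invariant, as is a reduced version $\rSz(K)$ for knots. The following conjecture goes back to this work; see also~\cite{Seed,SSS}. Write $\Sigma(K)$ for the double cover of $S^3$ branched along $K$.

\begin{conjecture}\label{conj}
For every knot $K$, $\dim\rSz(K)=\dim\HFa(\Sigma(K);\FF)$.
\end{conjecture}

A stronger form asserts that the two spectral sequences agree, and the unreduced form asserts that $\dim \Sz(K)=2\dim\HFa(\Sigma(K);\FF)$. Seed's extensive computations support the conjecture~\cite{Seed}. It would give an elementary, holomorphic-curve-free formula for the Floer homology of every branched double cover.

The higher faces of the cube also give rise to the Khovanov stable homotopy type of Lipshitz and Sarkar~\cite{LS14}. Both constructions refer to the closed circles in a resolution, so neither is visibly local. Lawson, Lipshitz and Sarkar nevertheless extended the homotopy type to tangles, first over Khovanov's arc algebras~\cite{Kho02,LLS23} and then over the platform algebras of Chen--Khovanov and Brundan--Stroppel~\cite{CK14,BS1,LLS22}. The second step consists of discarding certain generators. In Szab\'o's complex those generators do not span a subcomplex. We show here that they do after a change of basis. The resulting quotient is small enough to analyze for an infinite twist, and it turns out to grow faster than Floer homology can.

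\subsection{Statement of results}
Let $T_{n,m}$ denote the positive $(n,m)$ torus knot.

\begin{theorem}\label{thm:growth}
Let $d\geq2$ and $n\geq 2d^2+d+1$. If $m$ is coprime to $n$ and $m\geq 2nk$, then both $\Sz(T_{n,m})$ and $\rSz(T_{n,m})$ have dimension at least $\binom{k+d}{d}$.
\end{theorem}
(The proof is in Section~\ref{sec:finite}.)

For odd $n$, the Floer homology of the double cover of $T_{n,2nk+1}$ has dimension $2(n-2)k+1$. This gives:

\begin{theorem}\label{thm:false}
Conjecture~\ref{conj} is false. It fails for $T_{11,22k+1}$ whenever $k\geq 34$, and its unreduced form fails whenever $k\geq70$. Moreover, there is no polynomial $p$ such that $\dim\rSz(K)\leq p\bigl(\dim\HFa(\Sigma(K);\FF)\bigr)$ for all knots $K$.
\end{theorem}

In fact, no invariant of $3$-manifolds can take the place of $\HFa$ in the conjecture:

\begin{theorem}\label{thm:cover}
There are knots $K$ and $J$ with $\Sigma(K)\cong\Sigma(J)$ such that $\dim\rSz(K)\neq\dim\rSz(J)$ and $\dim\Sz(K)\neq\dim \Sz(J)$.
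\end{theorem}
(Theorems~\ref{thm:false} and~\ref{thm:cover} are deduced in Section~\ref{sec:appl}.)

The proof of Theorem~\ref{thm:growth} has four steps.
\begin{enumerate}
\item We construct a quotient of Szab\'o's complex whose associated graded complex is the Chen--Khovanov platform complex. (Sections~\ref{sec:functionals}--\ref{sec:pair}.)
\item For the infinite twist on $n$ strands, Szab\'o's spectral sequence is multiplicative. The spectral sequence of the quotient is a module over it, in which the unit survives. (Section~\ref{sec:saddles}.)
\item The second page of this module is the Yoneda algebra of the cohomology ring of a Grassmannian. In particular, it is free over a polynomial ring. (Section~\ref{sec:grass}.)
\item Szab\'o's differential is homogeneous for the $\delta$-grading. This leaves so little room for differentials that a polynomial ring on at least half as many generators survives. (Section~\ref{sec:survive}.)
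\end{enumerate}
Section~\ref{sec:background} collects the results we quote. No machine computation is used.

\begin{remark}
Several ideas are borrowed. The categorified Jones--Wenzl projector is due to Cooper--Krushkal and Rozansky~\cite{CK12,Roz14}. The polynomial action on it is Hogancamp's~\cite{Hog19}, and was predicted by Gorsky, Oblomkov and Rasmussen~\cite{GOR}; we do not assume their conjecture. Over $\CC$, the relation between projectors and Yoneda algebras of Grassmannians is due to Frenkel, Stroppel and Sussan~\cite{FSS,StSu}. Section~\ref{sec:grass} proves the version we need in characteristic two. For a single platform, a Floer-theoretic counterpart of our quotient is Grigsby and Wehrli's spectral sequence to sutured Floer homology~\cite{GW10}.
\end{remark}

\section{Background}\label{sec:background}

\subsection{Grading conventions}
Coefficients are in $\FF=\ZZ/2$ unless another ring is named. Let $D$ be a link diagram in the plane with $N$ crossings. A \emph{generator} $g$ consists of a vertex $v\in\{0,1\}^N$ and a labeling of the circles of the resolution $D_v$ by $1$ and $X$. Let $C(D)$ be the vector space with the generators as a basis.

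When $D$ is the closure of an $n$-strand tangle, we set
\[
h(g)=|v|-N,\qquad s(g)=n-\#\{\text{circles labeled }1\}+\#\{\text{circles labeled }X\},
\]
and
\[
q=s-h,\qquad \delta=(h+s)/2.
\]
So $h\leq0$, and multiplication by $X$ has $q$-degree $2$. Any two of these gradings determine the others. For other diagrams we use the same gradings up to an overall shift.

\subsection{Szab\'o's complex}
A \emph{decoration} $t$ of $D$ is an orientation of the surgery arc at each crossing. At a crossing which is given its $1$-resolution, there is instead a \emph{dual arc}, oriented by rotating the surgery arc a quarter turn. So, the circles and dual arcs of a generator form a directed graph. Given a face of the cube from $u$ to $v$, a circle of $D_u$ or $D_v$ is \emph{active} if it meets one of the crossings that change, and \emph{passive} otherwise.

Szab\'o defines a differential $d_t=d_1+d_2+\cdots$ on $C(D)$, where $d_1$ is Khovanov's differential and $d_r$ is a sum over $r$-dimensional faces. The properties we need are the following; all are in~\cite{Sza15}, and the rules are also summarized in~\cite{SSS}.

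\begin{enumerate}[label=(S-\arabic*),leftmargin=*]
\item\label{S:deg} The map $d_r$ changes $(h,s,\delta)$ by $(r,2-r,1)$.
\item\label{S:local} The map of a face depends only on its active circles and arcs, viewed in $S^2$. It is the identity on passive circles, and it vanishes unless the active circles and arcs form a connected set.
\item\label{S:filt} If $g$ appears in $d_tg'$, and a point of $D$ away from the crossings lies on a circle labeled $X$ in $g'$, then it lies on a circle labeled $X$ in $g$.
\item\label{S:types} Suppose $g$ appears in $d_tg'$ and at least two active circles of $g$ are labeled $1$. Then the face is of Szab\'o's type $A$, $C$ or $E$, and the active circles of $g$ and the dual arcs of the face are arranged as follows.
\begin{itemize}
\item Type $A$: they form a directed cycle.
\item Type $C$: they form two directed cycles with exactly one circle in common.
\item Type $E$: one active circle $Y$ is labeled $X$. Every other active circle meets just one of the arcs, which joins it to $Y$. The arcs to two such circles on the same side of $Y$ both point towards $Y$ or both point away from $Y$.
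\end{itemize}
\item\label{S:homotopy} For a crossing $\gamma$, let $H_\gamma$ be the sum of the following maps over the edges of the cube in direction $\gamma$: for a split, $1\mapsto1\otimes1$; for a merge, $X\otimes X\mapsto X$; all other labelings of the active circles go to zero. If $t$ and $t'$ differ only at $\gamma$, then $d_{t'}=d_t+H_\gamma d_t+d_tH_\gamma$. So, $1+H_\gamma$ is an isomorphism from $(C(D),d_t)$ to $(C(D),d_{t'})$.
\item\label{S:dual} Exchanging $1$ and $X$ identifies the dual of $C(D)$ with Szab\'o's complex for a diagram of the mirror link.
\end{enumerate}

The homology of $(C(D),d_t)$ is $\Sz$. By~\ref{S:filt}, the generators in which a chosen basepoint lies on a circle labeled $X$ span a subcomplex. Its homology is $\rSz$. Filtering by $h$ gives a spectral sequence whose $E_2$-page is Khovanov homology. We also write $d_r$ for the differential on $E_r$; it has the degree given in~\ref{S:deg}.

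\subsection{Infinite twists}\label{sec:twists}
We work in Bar-Natan's category of flat $(n,n)$-tangles and dotted cobordisms~\cite{Bar05}, with $X^2=0$. Write $1_n$ for the identity tangle and $U_1,\dots,U_{n-1}$ for the Temperley--Lieb generators. A flat tangle has a \emph{turnback} if it has fewer than $n$ through strands. Let $\br{T}$ be the complex of a tangle diagram $T$, normalized so that the all-$1$ resolution is unshifted. Then $\Hom(1_n,\br T)$ is the Khovanov complex of the closure $\cl(T)$. The product
\[
\Hom(1_n,\br{T})\otimes\Hom(1_n,\br{T'})\to\Hom(1_n,\br{TT'})
\]
is induced by $n$ saddles from $\cl(T)\amalg\cl(T')$ to $\cl(TT')$.

Let $\beta=\sigma_1^{-1}\cdots\sigma_{n-1}^{-1}$. Its all-$1$ resolution is $1_n$, so there are inclusions $1_n\subset\br{\beta}\subset\br{\beta^2}\subset\cdots$. Let $D_m=\cl(\beta^m)$, a diagram of the mirror of the $(n,m)$ torus link. By a \emph{linear functor} we mean a graded linear functor from Bar-Natan's category to finite-dimensional graded vector spaces.

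\begin{citethm}[Cooper--Krushkal~\cite{CK12}, Rozansky~\cite{Roz14}, Hogancamp~\cite{Hog19}]
There is a complex $P_n$, supported in degrees $h\leq0$, and a map $\iota\colon1_n\to P_n$ with the following properties.
\begin{enumerate}[label=\textup{(P-\arabic*)},leftmargin=*]
\item\label{P:kill} $U_iP_n\simeq0\simeq P_nU_i$ for all $i$, and the cone of $\iota$ is homotopy equivalent to a bounded-above complex of tangles with turnbacks.
\item\label{P:limit} The map $\iota$ extends, uniquely up to homotopy, to each $\br{\beta^m}$. For any linear functor $\Psi$, these extensions induce an isomorphism $\colim_mH(\Psi\br{\beta^m})\cong H(\Psi P_n)$.
\item\label{P:ring} The algebra $R=H(\End P_n)\cong H(\Hom(1_n,P_n))$ is commutative. As a bigraded vector space, it is a subquotient of $\FF[u_1,\dots,u_n]\otimes\Lambda[\xi_1,\dots,\xi_n]$, where
\[
(h,q)(u_k)=(2-2k,2k),\qquad(h,q)(\xi_k)=(1-2k,2k+2).
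\]
Each $u_k$ defines a class in $R$, which spans $R$ in its bidegree.
\item\label{P:fg} $P_n$ is homotopy equivalent to a complex $\FF[u_1,\dots,u_n]\otimes B$, where $B$ is a finite sum of shifted flat tangles, the differential is $\FF[u_1,\dots,u_n]$-linear, and multiplication by $u_k$ represents the class $u_k\in R$.
\end{enumerate}
\end{citethm}

In terms of the other two gradings,
\begin{equation}\label{eq:degrees}
(s,\delta)(u_k)=(2,2-k),\qquad(s,\delta)(\xi_k)=(3,2-k).
\end{equation}
By the uniqueness in~\ref{P:limit}, the maps $\br{\beta^m}\to P_n$ are compatible with products. So, the saddle products converge to the multiplication on $R$, and to its action on $H(\Psi P_n)$.

The following form of the standard stabilization estimate will make our bounds explicit.

\begin{lemma}\label{lem:stable}
For $m\geq2n$, the Khovanov homology of the quotient $C(D_m)/C(D_{2n})$ vanishes in degrees $h\geq-4(n-1)$.
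\end{lemma}
\begin{proof}
The quotient is filtered by the complexes of the diagrams $\cl(\beta^jT)$, shifted down in $h$ by at least $1$, where $j\geq2n$ and $T$ has a turnback. The braid $\beta^{2n}$ consists of two full twists. Pull the turnback through them. This removes $4$ crossings between its two strands, all positive since the strands are oppositely oriented. It also removes $8(n-2)$ crossings with other strands, half of them positive. So, the number $n_+$ of positive crossings drops by $4(n-1)$. The invariant homological grading is $h+n_+$, and the new diagram is supported in $h\leq0$. Hence the homology of $\cl(\beta^jT)$ is supported in $h\leq-4(n-1)$.
\end{proof}

\subsection{Platform algebras}\label{sec:platform-algebras}
Write $n=a+b$. A \emph{weight} is a sequence of $a$ symbols $\vee$ and $b$ symbols $\wedge$. The platform algebra $K=K_{a,b}$ is a positively graded $\ZZ$-algebra with a finite basis and an idempotent $e_\lambda$ for each weight~\cite{CK14,Str09,BS1}. Each flat $(n,n)$-tangle $T$ has an associated $K$-bimodule $K(T)$. Exactly one weight has no cups in its cup diagram, namely $\omega=\wedge^b\vee^a$.

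We are interested in the linear functor
\[
\Psi(T)=e_\omega K(T)e_\omega\otimes\FF,
\]
which has a direct description. Draw $\cl(T)$ by closing the first $b$ strands to the left and the last $a$ strands to the right. Draw a horizontal ray to the left which crosses each of the $b$ left closing arcs once, and similarly a ray to the right. Then $\Psi(T)$ is the quotient of $\Hom(1_n,T)$ by the labelings in which some circle meets one of the rays twice, or meets one of the rays and is labeled $X$. In $S^2$, the diagram $\cl(T)$ does not depend on $(a,b)$.

We use the following facts, mostly from Brundan and Stroppel~\cite{BS1,BS2}. The first three hold after tensoring with any field.

\begin{enumerate}[label=(K-\arabic*),leftmargin=*]
\item\label{K:koszul} $K$ is Koszul and has finite global dimension.
\item\label{K:functors} $T\mapsto K(T)$ is functorial for dotted cobordisms, and takes composition of tangles to tensor product. The functor $K(U_i)\otimes_K-$ is exact, and self-adjoint up to a shift. If $T$ has a turnback then each $K(T)e_\mu$ is a sum of shifts of projective modules $Ke_\lambda$ with $\lambda\neq\omega$. Conversely, for $\lambda\neq\omega$ there is an $i$ such that, up to shifts, $Ke_\lambda$ is a summand of $K(U_i)e_\lambda$ and $e_\lambda K$ is a summand of $e_\lambda K(U_i)$.
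\item\label{K:truncate} For $a'\leq a$ and $b'\leq b$, let $f$ be the sum of the $e_\lambda$ over the weights which begin with $\wedge^{b-b'}$ and end with $\vee^{a-a'}$. Deleting these symbols identifies $fKf$ with $K_{a',b'}$. This also holds over $\ZZ$.
\item\label{K:perv} The category of $K\otimes\CC$-modules is equivalent to the category of Schubert-constructible perverse sheaves on the Grassmannian $\Gr(a,n)$~\cite{Bra02,Str09}, and its $\Ext$ groups agree with those in the derived category of sheaves~\cite{BGS}. Weights correspond to partitions in an $a\times b$ rectangle, and simple modules to the intersection complexes of the corresponding Schubert varieties. The weight $\omega$ corresponds to the empty partition, and so to the constant sheaf. The weights in~\ref{K:truncate} correspond to the partitions in an $a'\times b'$ rectangle.
\end{enumerate}

\section{Szab\'o's complex with platforms}

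\subsection{A family of functionals}\label{sec:functionals}
\begin{definition}
A \emph{platform} for a diagram $D$ is a ray in the plane which is transverse to $D$ and avoids the crossings. A generator is \emph{good} if each of its circles meets the platform at most once, and the circles which meet the platform are labeled $1$. We call these circles \emph{lines}.
\end{definition}

Each line encloses the endpoint of the platform, so the lines are nested. The generators which are not good span a subcomplex for $d_1$, but not for $d_t$:

\begin{example}
Suppose that a good generator has a circle labeled $X$ between two consecutive lines, with a dual arc pointing from that circle to each line. Undoing both surgeries gives a circle which meets the platform twice. This face has type $E$, and contributes to $d_2$.
\end{example}

Reversing one of the two arcs would remove this term. No single decoration is adapted to every resolution, so we will use a different decoration for each generator.

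Fix a reference decoration $t_0$, and give $C(D)$ the differential $d=d_{t_0}$. The transpose of $H_\gamma$ sends a generator $g$ to zero or to a generator $g^\gamma$. It is non-zero in just two cases:
\begin{enumerate}[label=(\roman*)]
\item The dual arc $\gamma$ joins two different circles labeled $1$. In $g^\gamma$ they are merged into a circle labeled $1$.
\item Both ends of the dual arc $\gamma$ lie on a circle labeled $X$. In $g^\gamma$ it is split into two circles labeled $X$.
\end{enumerate}
In both cases, every point of $D$ keeps its label. It follows that the maps $H_\gamma$ commute: two arcs of $g$ can be undone in succession exactly when each does not mix the labels, the arcs on the $1$-labeled circles form a forest, and the arcs on the $X$-labeled circles each add a circle, and this does not depend on the order. Also $H_\gamma^2=0$. So, by~\ref{S:homotopy}, for each decoration $t$ there is a chain isomorphism
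\[
G_t=\prod_{\gamma\,:\,t(\gamma)\neq t_0(\gamma)}(1+H_\gamma)\colon(C(D),d)\to(C(D),d_t).
\]
It preserves $\delta$. For a generator $g$, let $g^*$ be the dual basis vector and let
\[
\pi_{g,t}=g^*\circ G_t\in C(D)^*.
\]
This functional is $g^*$ plus terms with smaller $h$, and depends only on the orientations of the dual arcs of $g$. By construction,
\begin{align}
\pi_{g,t}\circ d&=\sum_{g'}\langle d_tg',g\rangle\,\pi_{g',t},\label{eq:pi-d}\\
\pi_{g,t'}&=\pi_{g,t}+\pi_{g^\gamma,t}\quad\text{if $t$ and $t'$ differ only at $\gamma$},\label{eq:pi-flip}
\end{align}
where the last term is zero if $g^\gamma$ is not defined.

\begin{definition}
Let $g$ be good. An \emph{inward path} is a directed path of dual arcs of $g$, passing only through circles labeled $1$, from a line to a line inside it. A decoration is \emph{admissible at $g$} if there is no inward path. Let $\cG\subset C(D)^*$ be the span of the $\pi_{g,t}$ with $g$ good and $t$ admissible at $g$.
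\end{definition}

Since the lines are nested, any inward path can be shortened to a \emph{minimal} one, which runs from a line $Z'$ to the next line $Z$ inside it, meets no other line, and meets no circle twice. Its first arc lies inside $Z'$ and has exactly one end on $Z'$. Its last arc lies outside $Z$ and has exactly one end on $Z$. In particular, $t$ is admissible at $g$ if it satisfies the following condition:
\begin{itemize}
\item[$(*)$] Every dual arc which lies inside a line and has exactly one end on that line points towards the line.
\end{itemize}

\begin{lemma}\label{lem:basis}
For each good $g$, choose a decoration $t_g$ which is admissible at $g$. Then the $\pi_{g,t_g}$ form a basis of $\cG$.
\end{lemma}
\begin{proof}
They have distinct leading terms, so they are independent. To see that they span, it suffices, by induction on $h$, to prove the following: if $t$ and $t'$ are admissible at $g$, then $\pi_{g,t}+\pi_{g,t'}$ is a sum of functionals $\pi_{g',t''}$ with $g'$ good, $t''$ admissible at $g'$, and $h(g')<h(g)$.

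First, $t$ and $t'$ are connected by reversing one arc at a time, through admissible decorations. Indeed, reversing an arc which violates $(*)$ produces an arc that arrives at a line from the inside. No minimal inward path uses such an arc, so admissibility is preserved. Once $(*)$ holds, the arcs it does not mention can be reversed freely.

So, assume that $t$ and $t'$ differ only at $\gamma$. By~\eqref{eq:pi-flip}, we must check that if $g^\gamma$ is defined then it is good and $t$ is admissible at it. In case~(ii), the circles labeled $1$ and the arcs between them are unchanged, and this is clear. In case~(i), $\gamma$ does not join two lines, since it would be an inward path for $t$ or $t'$. Hence $g^\gamma$ is good. A minimal inward path for $t$ at $g^\gamma$ meets the merged circle at most once. It therefore gives a path at $g$, after inserting $\gamma$ once if necessary. That path is inward for $t$ or for $t'$, a contradiction.
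\end{proof}

\subsection{A lemma on lines}
\begin{lemma}\label{lem:closed}
If $\pi\in\cG$ then $\pi\circ d\in\cG$.
\end{lemma}
\begin{proof}
Fix a good generator $g$. Choose $t$ so that, for each line $Z$ of $g$, the dual arcs with exactly one end on $Z$ point towards $Z$ if they lie inside $Z$, and away from $Z$ if they lie outside $Z$. This is consistent for arcs joining two lines, and $t$ satisfies $(*)$. Suppose that $g$ appears in $d_tg'$. By Lemma~\ref{lem:basis} and~\eqref{eq:pi-d}, it suffices to show that $g'$ is good and $t$ is admissible at $g'$.

We claim that at most one line of $g$ is active. Otherwise,~\ref{S:types} applies.

For types $A$ and $C$, some active line $Z$ is not a circle common to two cycles. It lies on a directed cycle of length at least two. The rest of this cycle is connected and disjoint from $Z$, so the two arcs of the cycle at $Z$ lie on the same side of $Z$. One points towards $Z$ and the other away, contrary to the choice of $t$.

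For type $E$, two active lines $Z$ and $Z'$, with $Z$ inside $Z'$, are joined to the circle $Y$. So, $Y$ lies between them. Since $Y$ is labeled $X$, it misses the platform, and hence both lines lie outside $Y$. By the choice of $t$, the arc from $Z$ points towards $Y$ and the arc to $Z'$ points away from $Y$. This contradicts~\ref{S:types}, and proves the claim.

Thus, all but at most one of the points where $D$ meets the platform lie on passive lines. So, these points lie on distinct circles of $g'$. The circles are labeled $1$, by~\ref{S:filt}. Hence $g'$ is good.

Finally, suppose that there is a minimal inward path at $g'$, from $Z'$ to $Z$. Its arcs are also dual arcs of $g$. At least one of $Z$ and $Z'$ is passive, and so is a line of $g$. If $Z'$ is passive, the first arc of the path lies inside $Z'$ and points away from it. If $Z$ is passive, the last arc lies outside $Z$ and points towards it. Both contradict the choice of $t$.
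\end{proof}

\subsection{A pair of platforms}\label{sec:pair}
From now on, diagrams have two platforms, with spaces of functionals $\cG_1$ and $\cG_2$. A generator is \emph{good} if it is good for both platforms.

\begin{definition}
Let $M(D)$ be the quotient of $C(D)$ by the annihilator of $\cG_1\cap\cG_2$.
\end{definition}

By Lemma~\ref{lem:closed}, $M(D)$ is a quotient complex. It is graded by $\delta$ and filtered by $h$.

\begin{proposition}\label{prop:M}
The associated graded complex of $M(D)$ is the quotient of the Khovanov complex by the generators which are not good. In particular, for $D=\cl(T)$ with the two platforms of Section~\ref{sec:platform-algebras}, it is $\Psi\br T$.
\end{proposition}
\begin{proof}
A dual arc lies in a single complementary region of the circles, and each region has at most one outer boundary circle. So, for any $g$ there is a decoration $t_g$ in which every dual arc that lies inside a circle, and has exactly one end on it, points towards that circle. If $g$ is good then $t_g$ satisfies $(*)$ for both platforms, and so $\pi_{g,t_g}\in\cG_1\cap\cG_2$. Conversely, by Lemma~\ref{lem:basis}, the leading term of any element of $\cG_1\cap\cG_2$ is a sum of duals of good generators. Subtracting and inducting on $h$, we see that the $\pi_{g,t_g}$ with $g$ good form a basis of $\cG_1\cap\cG_2$. The result follows by dualizing.
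\end{proof}

\begin{lemma}\label{lem:operations}
\leavevmode
\begin{enumerate}
\item If $D'$ is disjoint from $D$ and from the platforms, then $C(D'\amalg D)=C(D')\otimes C(D)$ and $M(D'\amalg D)=C(D')\otimes M(D)$ as filtered complexes.
\item Let $D^0$ and $D^1$ be the resolutions of $D$ at one crossing. The inclusion $C(D^1)\to C(D)$ descends to a filtered chain map $M(D^1)\to M(D)$. There are filtered chain maps $C(D^0)\to C(D^1)$ and $M(D^0)\to M(D^1)$ whose associated graded maps are induced by the saddle cobordism.
\end{enumerate}
\end{lemma}
\begin{proof}
The statement about $C$ in the first part follows from~\ref{S:local}. For $M$, note that $\pi_{g'\otimes g,t}=\pi_{g',t}\otimes\pi_{g,t}$. Goodness depends only on $g$, and so does admissibility, as a minimal inward path never reaches $D'$.

For the second part, $C(D)$ is the mapping cone of a filtered chain map $C(D^0)\to C(D^1)$ with the required leading term. Consider the basis $\{\pi_{g,t_g}\}$ from the previous proof. The elements with $g$ a generator of $D^0$ vanish on $C(D^1)$ and form such a basis for $D^0$. The others restrict to such a basis for $D^1$. So, there is an exact sequence
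\[
0\to M(D^1)\to M(D)\to M(D^0)\to0,
\]
which is split as a sequence of filtered vector spaces. The off-diagonal part of the differential is the required map.
\end{proof}

\subsection{A supply of saddles}\label{sec:saddles}
Fix $a$ and $b$, and give each $D_m$ the two platforms of Section~\ref{sec:platform-algebras}. Use the same reference decoration on each copy of $\beta$. Since $D_m$ is a partial $1$-resolution of $D_{m+1}$, Lemma~\ref{lem:operations} lets us define spectral sequences
\[
E_r(\cR)=\colim_mE_r(C(D_m)),\qquad E_r(\cM)=\colim_mE_r(M(D_m)).
\]
The first does not depend on $(a,b)$. By~\ref{P:limit} and Proposition~\ref{prop:M},
\[
E_2(\cR)=R,\qquad E_2(\cM)=H(\Psi P_n).
\]
Write $\mathbf 1\in E_2(\cM)$ for the class of the generator $g_0$ which labels every circle of the all-$1$ resolution by $1$. The quotient maps induce a morphism $E_r(\cR)\to E_r(\cM)$, given on $E_2$ by $y\mapsto y\cdot\mathbf 1$.

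\begin{proposition}\label{prop:mult}
For $r\geq2$, the product on $R$ and its action on $H(\Psi P_n)$ make $E_r(\cR)$ an algebra and $E_r(\cM)$ a module over it. The differentials satisfy the Leibniz rule.
\end{proposition}
\begin{proof}
Place $D_l$ above $D_m$, with the platforms meeting only $D_m$, and join the closing arcs by $n$ saddles. By Lemma~\ref{lem:operations}, this gives filtered chain maps
\begin{equation}\label{eq:products}
C(D_l)\otimes C(D_m)\to C(D_{l+m}),\qquad C(D_l)\otimes M(D_m)\to M(D_{l+m}).
\end{equation}
These induce pairings of spectral sequences, which on $E_2$ are the saddle products of Section~\ref{sec:twists}. A pairing of spectral sequences is determined by its effect on $E_2$. So, since the pairings on $E_2$ pass to the colimit, the pairings on every later page do too. The same reasoning gives associativity and unitality.
\end{proof}

\begin{lemma}\label{lem:unit}
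The class $\mathbf 1$ survives to a non-zero element of every page $E_r(\cM)$.
\end{lemma}
\begin{proof}
The generator $g_0$ has $h=0$, so it is a cycle. Its circles form two nests, one for each platform. Its dual arcs join consecutive circles in a nest, or join the outermost circles of the two nests. Let $t$ orient the first kind outwards and the second kind from left to right. Then $t$ satisfies $(*)$ for both platforms, so $\pi_{g_0,t}$ is a functional on $M(D_m)$.

No dual arc of $g_0$ has both ends on one circle, so every face ending at $g_0$ has at least two active circles there. These are all labeled $1$, and $t$ has no directed cycles. By~\ref{S:types}, $g_0$ does not appear in any $d_tg'$. So, $\pi_{g_0,t}$ is a cocycle by~\eqref{eq:pi-d}. It takes the value $1$ on $g_0$. Hence $g_0$ is not a boundary in any $M(D_m)$.
\end{proof}

\section{From platforms to Grassmannians}\label{sec:grass}
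In this section we compute $E_2(\cM)$. Only Khovanov homology is involved.

\subsection{The extension algebra of a simple module}
Let $L$ be the one-dimensional simple $K$-module of weight $\omega$.

\begin{lemma}\label{lem:frobenius}
Over any field, $\Ext^*_K(L,L)$ is a Frobenius algebra.
\end{lemma}
\begin{proof}
By~\ref{K:functors} and adjunction, $\Hom(Ke_\mu,K(U_i)\otimes L)=0$ for all $\mu$. So, $K(U_i)\otimes L=0$. Using~\ref{K:functors} again, $\Ext^*(L,Ke_\lambda)=0$ for all $\lambda\neq\omega$.

Since $K$ has finite global dimension, its bounded derived category has a Serre functor $\nu$, which is an equivalence. By Serre duality, $\Hom^*(Ke_\lambda,\nu L)=0$ for $\lambda\neq\omega$. So, every composition factor of the cohomology of $\nu L$ is $L$. There is therefore a non-zero map from the top cohomology group of $\nu L$ to the bottom one, factoring through $L$. But $\nu L$, like $L$, has no endomorphisms of negative degree and only scalar endomorphisms of degree zero. Hence $\nu L$ is a shift of $L$. Serre duality now gives the Frobenius form.
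\end{proof}

\begin{proposition}\label{prop:grass}
Over $\FF$, there is an isomorphism of graded algebras $\Ext^*_K(L,L)\cong H^*(\Gr(a,n);\FF)$.
\end{proposition}
\begin{proof}
The plan is to identify an integral form of the left side inside $H^*(\Gr(a,n);\CC)$. We may assume $a,b\geq1$.

By~\ref{K:koszul}, $K$ is quadratic over every field. So, its quadratic dual $A_{a,b}$ is defined over $\ZZ$, compatibly with base change. Over a field, this dual is the $\Ext$ algebra of the simple modules (up to reversing the multiplication), and its Hilbert series is determined by that of $K$. Thus $A_{a,b}$ is a free abelian group. Let $\Gamma_{a,b}=e_\omega A_{a,b}e_\omega$. By~\ref{K:perv}, $\Gamma_{a,b}$ is a lattice and a subring in $H^*(\Gr(a,n);\CC)$. By Lemma~\ref{lem:frobenius}, its multiplication pairing into the top degree is perfect modulo every prime, hence perfect over $\ZZ$.

Write $c_i$ and $\bar c_j$ for the Schubert classes of a column of length $i$ and a row of length $j$. After rescaling by a grading automorphism, we may assume that $c_1=\bar c_1$ generates $\Gamma_{a,b}$ in degree $2$. We will show that $\Gamma_{a,b}=H^*(\Gr(a,n);\ZZ)$.

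Dualizing~\ref{K:truncate} gives $A_{a',b'}=A_{a,b}/(1-f)$. So, $\Gamma_{a',b'}$ is a quotient of $\Gamma_{a,b}$. Over $\CC$, the kernel is spanned by maps that factor through intersection complexes of partitions not contained in the $a'\times b'$ rectangle. These maps vanish on the complement of the corresponding Schubert varieties. Hence the kernel lies in the span of the Schubert classes of those partitions, and equals that span by a dimension count. So, $\Gamma_{a',b'}$ is a lattice in $H^*(\Gr(a',a'+b');\CC)$, compatibly with restriction.

For $a',b'\geq1$, let $I$ and $\bar I$ be the kernels of the surjections from $\Gamma_{a',b'}$ to $\Gamma_{a'-1,b'}$ and to $\Gamma_{a',b'-1}$. They are saturated. Over $\CC$ they are generated by $c_{a'}$ and $\bar c_{b'}$, and each is the annihilator of the other. Since $\Gamma_{a',b'}$ and $\Gamma_{a',b'-1}$ are both Frobenius over $\ZZ$, there are isomorphisms of modules
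\[
I\cong\Hom_\ZZ(\Gamma_{a',b'-1},\ZZ)\cong\Gamma_{a',b'-1}.
\]
So, $I$ is principal, generated by $r(a',b')\,c_{a'}$ for some $r(a',b')\in\CC^\times$. Likewise, $\bar I$ is generated by its lowest-degree part.

Both ideals come from ideals of $A_{a',b'}$ generated by idempotents, so $I+\bar I$ is the kernel of the surjection to $\Gamma_{a'-1,b'-1}$. For $b'\geq2$, this says that $I$ maps onto the corresponding ideal of $\Gamma_{a',b'-1}$. Hence $r(a',b')=\pm r(a',1)$. For $b'=1$, the ideal $\bar I$ is generated by $c_1$ and has quotient $\ZZ$. So, $\Gamma_{a',1}=\ZZ[c_1]/(c_1^{a'+1})$. In this ring $c_{a'}=c_1^{a'}$, and therefore $r(a',1)=\pm1$.

Thus, the kernel of $\Gamma_{a',b}\to\Gamma_{a'-1,b}$ is generated by $c_{a'}$. This map is an isomorphism in degrees below that of $c_{a'}$. By induction on $a'$, the ring $\Gamma_{a',b}$ contains $c_1,\dots,c_{a'}$ and is generated by them. So, $\Gamma_{a,b}=H^*(\Gr(a,n);\ZZ)$. Now reduce modulo $2$.
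\end{proof}

\subsection{The second page}
Let $\Gamma=H^*(\Gr(a,n);\FF)$.

\begin{lemma}\label{lem:yoneda}
There is an algebra structure on $H(\Psi P_n)$, with unit $\mathbf 1$, such that $R$ acts through an algebra homomorphism $R\to H(\Psi P_n)$. Up to reversing the multiplication, this algebra is $\Ext^*_\Gamma(\FF,\FF)$. Classes of cohomological degree $p$ and internal degree $j$ correspond to classes with $(s,q)=(p,j)$.
\end{lemma}
\begin{proof}
Let $Y=K(P_n)e_\omega$, a bounded-above complex of projective modules. By~\ref{P:kill} and~\ref{K:functors}, $e_\lambda Y$ is acyclic for $\lambda\neq\omega$, and the cone of $Ke_\omega\to Y$ is equivalent to a bounded-above complex of modules $Ke_\lambda$ with $\lambda\neq\omega$. It follows that
\[
H(\End_KY)\cong H(\Hom_K(Ke_\omega,Y))=H(\Psi P_n).
\]
This gives the algebra structure and the homomorphism from $R$. It also follows that $\RHom_K(Y,L)\simeq\RHom_K(Ke_\omega,L)=\FF$.

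Since $K$ is Koszul, the cohomology of the dg algebra $\RHom_K(L,L)$ lies on the diagonal $h=-q$. So, this dg algebra is formal, and by Proposition~\ref{prop:grass} it is $\Gamma$. Consider the contravariant functor $\Theta=\RHom_K(-,L)$ to graded dg $\Gamma$-modules. The map
\[
\RHom_K(Y,Y')\to\RHom_\Gamma(\Theta Y',\Theta Y)
\]
is a quasi-isomorphism for $Y'=L$, hence for any finite extension of shifts of $L$.

By~\ref{P:fg}, we may assume that $Y$ is finite-dimensional in each range $q\leq N$. Its quotient $Y_{\leq N}$ by the part with $q>N$ has only $L$ as a composition factor of its cohomology, so is such a finite extension. Moreover, $Y$ is the homotopy limit of the $Y_{\leq N}$, and $\Theta Y$ is the homotopy colimit of the $\Theta Y_{\leq N}$, since both systems stabilize in each $q$-degree. So, the map above is a quasi-isomorphism for $Y'=Y$ as well. Finally, $\Theta Y$ has one-dimensional cohomology and $\Gamma$ is connected, so $\Theta Y\simeq\FF$.

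The degree-$j$ part of $\Gamma$ lies in $(h,q)=(j,-j)$. So, a class of cohomological degree $p$ and internal degree $j$ lies in $(h,q)=(p-j,j)$, and has $s=p$.
\end{proof}

\begin{proposition}\label{prop:E2}
Suppose that $a\geq2$ and $b\geq2a-1$, and let $S=\FF[u_{b+1},\dots,u_n]$. Then $E_2(\cM)$ is a free $S$-module. More precisely, $E_2(\cM)=S\otimes\Phi$, where $\Phi$ is a bigraded subspace which contains $\mathbf 1$ and is supported in
\[
-a(a-1)/2\leq\delta\leq0.
\]
\end{proposition}
\begin{proof}
The ring $\Gamma$ is a complete intersection, with generators in degrees $2,4,\dots,2a$ and decomposable relations in degrees $2(b+1),\dots,2n$. The Yoneda algebra of such a ring is well known~\cite[Section 10.2]{Avr98}. It contains a central polynomial algebra $\FF[\chi_{b+1},\dots,\chi_n]$, and is free over it on the square-free ordered products of classes $\varepsilon_1,\dots,\varepsilon_a$. Here
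\[
(s,q)(\chi_k)=(2,2k),\qquad(s,q)(\varepsilon_i)=(1,2i).
\]
Let $\Phi$ be the span of these products. Since $\delta(\varepsilon_i)=1-i$, it has the stated support. It remains to show that $u_k$ maps to $\chi_k$ for each $k>b$.

The class $u_k$ also has $(s,q)=(2,2k)$. The products $\varepsilon_i\varepsilon_j$ with $i<j$ have $q\leq2(2a-1)\leq 2b$. So, for $k>b$, the image of $u_k$ is $\chi_k$ or $0$. For $k\leq b$, the image of $u_k$ is nilpotent. Indeed, $u_k^N$ has $s=2N$ and $q\leq2bN$, while a non-zero class with $s=2N$ has $q\geq(b+1)(2N-a)$.

By~\ref{P:fg}, $H(\Psi P_n)$ is finitely generated over $\FF[u_1,\dots,u_n]$, and hence over $S$. As it is free over $\FF[\chi_{b+1},\dots,\chi_n]$, no $u_k$ with $k>b$ can map to zero.
\end{proof}

\section{Growth}

\subsection{A polynomial ring survives}\label{sec:survive}
Fix $d\geq2$ and $n\geq2d^2+d+1$.

\begin{proposition}\label{prop:survive}
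There is a decomposition $n=a+b$, and there are classes $y_1,\dots,y_d\in R$, each of the form $u_k$ or $u_k^2$, with the following properties. Each $y_i$ is a cycle on every page $E_r(\cR)$. For every $r\geq2$, the classes $y_1^{i_1}\cdots y_d^{i_d}\cdot\mathbf 1$ are linearly independent in $E_r(\cM)$.
\end{proposition}
\begin{proof}
\emph{Step 1: choosing the platforms.}
The differential $d_2$ preserves $s$ and raises $\delta$ by $1$. By~\ref{P:ring} and~\eqref{eq:degrees}, $d_2u_k$ is $0$ or $u_{k-1}$. If it is $u_{k-1}$ then $d_2u_{k-1}=0$. So, we can choose $a\in\{2d-1,2d\}$ such that, with $b=n-a$,
\[
d_2u_{b+1}=0.
\]
Since $b\geq2d^2-d+1$, we have
\begin{equation}\label{eq:inequalities}
b\geq2a-1,\qquad b>a+1,\qquad b>a(a-1)/2.
\end{equation}
In particular, Proposition~\ref{prop:E2} applies.

\emph{Step 2: the homology of $S$.}
The algebra $S=\FF[u_{b+1},\dots,u_n]$ acts freely on $E_2(\cM)$, so it embeds in $R$. It is closed under the derivation $d_2$. The differential algebra $(S,d_2)$ is a tensor product of factors of two kinds: $\FF[u_k]$ with zero differential, and $\FF[u_k,u_{k-1}]$ with $d_2u_k=u_{k-1}$. In characteristic two, the second kind has homology $\FF[u_k^2]$. So, $S'=H(S,d_2)$ is a polynomial ring on at least $\lceil a/2\rceil=d$ generators. Each generator is either some $u_k$ with $d_2u_k=0$, or some $u_k^2$, and in both cases $k>b$.

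\emph{Step 3: the generators of $S'$ are permanent cycles in $E_r(\cR)$.}
Let $r\geq3$. By~\ref{S:deg}, the class $d_ru_k$ has $s\leq1$ and $\delta=3-k<0$. The class $d_r(u_k^2)$ has $s\leq3$ and
\[
\delta=5-2k\leq3-2b<2-n,
\]
where the last inequality uses $b>a+1$. On the other hand, by~\ref{P:ring} and~\eqref{eq:degrees}, the part of $R$ with $s\leq1$ is spanned by the unit, and the part with $s\leq3$ is supported in $\delta\geq2-n$. So, all these differentials vanish.

\emph{Step 4: the spectral sequence $E_r(\cM)$.}
In $E_2(\cM)=S\otimes\Phi$, every element divisible by some $u_k\in S$ is supported in $\delta\leq1-b$. Every differential raises $\delta$ by exactly $1$, so sends a class coming from $\Phi$ into the range $\delta\geq1-a(a-1)/2$. By~\eqref{eq:inequalities}, these two ranges are disjoint.

Thus, $d_2$ preserves $\Phi$. By the Leibniz rule, $E_2(\cM)$ is the tensor product of the complexes $S$ and $\Phi$, so $E_3(\cM)=S'\otimes\Phi_3$ with $\Phi_3=H(\Phi,d_2)$. Suppose, inductively, that $E_r(\cM)=S'\otimes\Phi_r$, where $\Phi_r$ is a subquotient of $\Phi$. Then $d_r$ is $S'$-linear by Step~3, and preserves $\Phi_r$ for the same reason as before. So, $E_{r+1}(\cM)=S'\otimes H(\Phi_r,d_r)$.

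By Lemma~\ref{lem:unit}, $\mathbf 1$ is non-zero in every $\Phi_r$. Hence $S'\cdot\mathbf 1$ is a free $S'$-module on every page. Take $y_1,\dots,y_d$ to be any $d$ of the generators of $S'$.
\end{proof}

\subsection{Return to finite twists}\label{sec:finite}
\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Let $y_1,\dots,y_d$ be as in Proposition~\ref{prop:survive}. Each has $h(y_i)\geq-4(n-1)$. Since everything lies in $h\leq0$, only finitely many differentials could be non-zero on $y_i$. So, for $l$ large, there is a cycle $z_i\in C(D_l)$, supported in $h\geq h(y_i)$, whose leading term represents $y_i$.

We can arrange that $z_i$ lies in $C(D_{2n})$. Indeed, consider its image in $C(D_l)/C(D_{2n})$. Applying Lemma~\ref{lem:stable} one degree at a time, this image is the boundary of a chain supported in $h\geq h(y_i)-1$. Lift that chain to $C(D_l)$ and subtract its boundary from $z_i$. This changes the leading term only by a $d_1$-boundary.

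Now let $m\geq2nk$. For each monomial of degree at most $k$ in the $y_i$, multiply the corresponding cycles $z_i$ using~\eqref{eq:products}, and include the result in $C(D_m)$. This gives $\binom{k+d}{d}$ cycles. The leading terms of their images in $M(D_m)$ represent the classes $y_1^{i_1}\cdots y_d^{i_d}\cdot\mathbf 1$ in the colimit. Those classes are independent in every $E_r(\cM)$. So, the leading terms are independent in every $E_r(M(D_m))$, and the cycles are independent in $H(M(D_m))$. In other words,
\begin{equation}\label{eq:rank}
\operatorname{rank}\bigl(H(C(D_m))\to H(M(D_m))\bigr)\geq\binom{k+d}{d}.
\end{equation}
By~\ref{S:dual}, $H(C(D_m))$ is dual to $\Sz(T_{n,m})$. This proves the unreduced statement.

For the reduced statement, put the basepoint where $D_m$ meets a platform. Let $C_X\subset C(D_m)$ be the subcomplex in which the basepoint is labeled $X$. The maps $H_\gamma$ preserve the label of each point, so every $\pi_{g,t}$ with $g$ good vanishes on $C_X$. Hence the map in~\eqref{eq:rank} factors through $H(C(D_m)/C_X)$. By~\ref{S:dual}, this group is dual to $\rSz(T_{n,m})$.
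\end{proof}

\section{Some applications}\label{sec:appl}

\subsection{Comparison with Heegaard Floer homology}
\begin{proof}[Proof of Theorem~\ref{thm:false}]
Let $n$ be odd and $k\geq1$. The double cover of $T_{n,2nk+1}$ is the Brieskorn sphere $\Sigma(2,n,2nk+1)$. Up to orientation, this is $-1/k$ surgery on $T_{2,n}$~\cite{Mos71}. The knot $T_{2,n}$ has a positive lens space surgery, and has genus $g=(n-1)/2$. For such a knot, the rational surgery formula~\cite[Section 9]{OS11} gives $1+2k(2g-1)$ as the dimension of $\HFa$ of $-1/k$ surgery. Thus,
\[
\dim\HFa(\Sigma(T_{n,2nk+1});\FF)=2(n-2)k+1.
\]

Take $n=11$ and $d=2$ in Theorem~\ref{thm:growth}. Both versions of Szab\'o homology of $T_{11,22k+1}$ have dimension at least $(k+1)(k+2)/2$. This exceeds $18k+1$ for $k\geq34$, and exceeds $2(18k+1)$ for $k\geq70$.

For the last statement, choose $d\geq2$ larger than the degree of $p$, fix an odd $n\geq2d^2+d+1$, and let $k\to\infty$.
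\end{proof}

\begin{remark}
The first counterexample given by Theorem~\ref{thm:false} is $T_{11,749}$. We have only bounded the dimension of Szab\'o homology from below, and have not tried to find the smallest counterexample. The $\delta$-grading is essential in Steps~3 and~4 of Proposition~\ref{prop:survive}; nothing there applies to a differential which is homogeneous only modulo $2$.
\end{remark}

\subsection{Knots with the same double cover}
Watson used surgeries on torus knots to show that Khovanov homology is not an invariant of the branched double cover~\cite{Wat10}. The same kind of example works here.

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
The knot $T_{2,11}$ is strongly invertible. By the Montesinos trick~\cite{Mon75}, $-1/k$ surgery on it is the double cover of a link $J_k$, obtained from a fixed diagram by inserting $k$ half twists in two strands. Since the cover is a homology sphere, $J_k$ is a knot. Replacing every $J_k$ by its mirror if necessary, we have $\Sigma(J_k)\cong\Sigma(T_{11,22k+1})$.

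The two resolutions of a crossing in the twist region are $J_{k-1}$ and a link which does not depend on $k$. By the skein exact sequence, the dimensions of the reduced and unreduced Khovanov homologies of $J_k$ grow at most linearly in $k$. So, the same is true of $\rSz(J_k)$ and $\Sz(J_k)$. By Theorem~\ref{thm:growth}, the dimensions for $T_{11,22k+1}$ grow at least quadratically. Take $K=T_{11,22k+1}$ and $J=J_k$ with $k$ large.
\end{proof}

\end{document}
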